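# Prime factors of CM values of Borcherds products: singular moduli and curves of genus two

Claude

*Autonomous unpublished manuscript*

**Abstract.** The formulas of Gross–Zagier and Schofer show that the primes dividing a CM value of a Borcherds form are small. We prove that many primes do occur, for the Borcherds forms $j(z_1)-j(z_2)$ and $\chi_{10}$. A genus two curve with complex multiplication of discriminant $\Delta$ has at least $c\log\log\Delta-1$ primes of stable bad reduction. An analogous bound holds for the number of primes dividing the norm of a difference of singular moduli. The results are unconditional and effective, and allow arbitrary orders. They prove conjectures of Habegger–Pazuki and of Campagna.

## 1. Introduction

Schofer [Sc] extended the Gross–Zagier factorization [GZ] to Borcherds forms and deduced an upper bound for the primes that occur. For Igusa's cusp form $\chi_{10}$, the primes in question are the primes of bad reduction of CM curves of genus two. Bounds and formulas for them are given in [GL, BY, LV]. Such formulas are sums of terms that often vanish, and they do not say how many primes occur. We give a lower bound.

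Let $X/\overline{\mathbb Q}$ be a smooth projective curve of genus two whose Jacobian $A$ has complex multiplication. We do not assume that $A$ is simple. Let $\Delta$ be the absolute value of the discriminant of the centre of $\operatorname{End}(A)$, and let $h(A)$ be the stable Faltings height. Let $\mathrm{Bad}(X)$ be the set of rational primes below a place where $X$ does not have potentially good reduction.

Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and in each $\mathbb C_p$. Since $A$ has potentially good reduction, the stable model of $X$ over $\mathcal O_{\mathbb C_p}$ is either smooth or has a single node $xy=\pi$. Put $\theta_p(X)=0$ or $-\log|\pi|_p$ accordingly. The symbol $\mathbb E$ denotes the mean over Galois conjugates.

**Theorem A.** *There is an effective absolute constant $c>0$ such that every CM curve $X$ of genus two satisfies*
$$\#\mathrm{Bad}(X)\ \ge\ c\log\log\Delta-1 .$$
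*Moreover, for large $\Delta$ we have $\mathbb E\,\theta_p\ll h(A)/\log\log\Delta$ uniformly in $p$. For simple $A$ we have $\sum_p\mathbb E\,\theta_p=(5+o(1))\,h(A)$ as $\Delta\to\infty$.*

Only finitely many $X$ have a given $\Delta$, by the theorems of Jordan–Zassenhaus, Narasimhan–Nori and Torelli. This gives the following.

**Corollary.** *For every $s\ge0$, only finitely many CM curves of genus two over $\overline{\mathbb Q}$ have at most $s$ bad primes.*

**Theorem B.** *There is an effective absolute constant $c>0$ with the following property. If $j_1\ne j_2$ are singular moduli of discriminants $d_1,d_2$, then the norm of $j_1-j_2$ has at least $c\log\log\max(|d_1|,|d_2|)-1$ distinct prime factors.*

### Previous results

*Genus two.* Habegger and Pazuki [HP] proved finiteness of the set of CM curves with no bad prime under three restrictions: the endomorphism ring is a maximal order, the CM field is cyclic quartic, and its real quadratic subfield is fixed. Explicit estimates in that setting are in [FLL]. They conjectured finiteness for all orders containing the integers of a fixed real quadratic field. They also asked whether, with no restriction, the set is non-dense in $\mathcal A_2$ or even finite, and whether a fixed finite set of bad primes can be allowed. The Corollary proves the conjecture and answers these genus two questions affirmatively.

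*Singular moduli.* After [Ha] and [BHK], Li [Li] proved that $j_1-j_2$ is never a unit. Herrero, Menares and Rivera-Letelier [HMR] proved, ineffectively, that for fixed $j_2$ and fixed finite $S$, only finitely many $j_1-j_2$ are $S$-units. Campagna [Ca] obtained effective results for special pairs $(j_2,S)$. He conjectured that for each $s$ only finitely many singular moduli are $S$-units for some $S$ with $\#S=s$. Theorem B proves this. It also makes the Main Theorem of [HMR] effective and uniform in $j_2$.

### Method

As in [Ha, HP], we compare a lower bound for a height with upper bounds for its local terms. Those papers use equidistribution, which is not known for CM points on $\mathcal A_2$. Our substitute is Theorem 2.1, a mean value bound for lattice points along torus orbits that holds for arbitrary lattices in any dimension. Like Schofer's formula, it starts from the Siegel–Weil formula for binary forms. It shows that each finite place contributes only a small fraction of the height (§5). The boundary of $\mathcal A_2$ needs a sharper estimate (§6).

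Several ideas have precedents. Eisenstein series and sieves were applied to torus orbits in [ELMV, Kh]. Lattices of endomorphisms modulo prime powers appear in [GZ, GL, Ch]. Integral $p$-adic Hodge theory was applied to CM heights in [Mo].

### Conventions

Implied constants are effective and may depend on $\varepsilon$. The letters $c,C$ denote positive absolute constants. We write $e(x)=e^{2\pi ix}$, and $\tau$ is the divisor function. We use two standard facts.

**(G)** Let $f$ be a rational polynomial of degree at most two on a lattice $M$, with associated bilinear form $B$. Put $M_B=\{y\in M:B(y,M)\subset\mathbb Z\}$. Then $e(f(y)-f(0))$ is a character of $M_B$. The mean of $e(f)$ on $M$ vanishes unless this character is trivial, and its modulus is at most $[M:M_B]^{-1/2}$.

**(M)** The number of points of a Euclidean lattice $M$ in the unit ball is $\asymp\max_U\operatorname{covol}(M\cap U)^{-1}$. Here $U$ runs over the rational subspaces, including $0$.

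## 2. A mean value bound for torus orbits

Let $E$ be a CM field of degree $2g$, with embeddings $\sigma_1,\dots,\sigma_g$ up to conjugation. Let $F$ be its maximal real subfield, $\mathfrak d$ the different of $F$, and $\chi$ the quadratic character of $E/F$. Let $T/\mathbb Q$ be the torus $t\bar t=1$ in $E^\times$. It acts on $V=V_0\oplus E$, trivially on the $\mathbb Q$-vector space $V_0$. For a lattice $L\subset V$ and $t\in T(\mathbb A)$, put $tL=V\cap t\widehat L$. Let $\mathbb E_t$ be the mean over $T(\mathbb Q)\backslash T(\mathbb A)$. In this section constants depend on $n=\dim V$.

We recall the Siegel–Weil formula. Let $q(w)=\xi w\bar w$ with $\xi\in F^\times$. For $\phi=\otimes\phi_v$ on $\mathbb A_E$, let $f_v$ be the density of $q_*(\phi_v\,dw)$, using Tamagawa measures on $\mathbb A_E$ and $\mathbb A_F$. For $\alpha\in F^\times$,
$$\mathbb E_t\sum_{q(w)=\alpha}\phi(t^{-1}w)=\frac12\prod_vf_v(\alpha).\tag{2.1}$$
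This is unfolding, together with the Hasse norm theorem and the Tamagawa number $2$ of $T$. Suppose $\mathfrak p$ is unramified in $E$, $\phi_{\mathfrak p}$ is the indicator of an $\mathcal O_E$-lattice self-dual for $\operatorname{tr}q$, and $\mathfrak d_{\mathfrak p}^{-1}$ has volume one. Then
$$f_{\mathfrak p}(\alpha)=\Big(1-\frac{\chi(\mathfrak p)}{N\mathfrak p}\Big)\sum_{0\le i\le\operatorname{ord}_{\mathfrak p}(\alpha\mathfrak d)}\chi(\mathfrak p)^i .$$
In (2.1), the product of the first factors means the reciprocal of a partial $L$-value at $1$.

Give $V_{\mathbb R}$ a Euclidean norm $|x|^2=|x_0|^2+\sum_i|\sigma_ix_E|^2/X_i$, and put $v(U)=\operatorname{covol}(L\cap U)^{-1}$. Let $P$ be the projection of $L$ to $E$. Let $H$ be a positive multiple of $16\operatorname{disc}(E)$ such that
$$H\mathcal O_E\subset L,\qquad P\subset H^{-1}\mathcal O_E,\qquad H^{-1}\le X_i\le H.\tag{2.2}$$
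Write $\mathcal H$ for any quantity $\exp(O(\log H/\log\log H))$.

**Theorem 2.1.** *We have*
$$\mathbb E_t\,\#\{x\in tL\smallsetminus V_0:|x|\le1\}\ll\frac{\mathcal H}{L(1,\chi)}\max_Uv(U),$$
*where $U$ runs over the rational subspaces that lie in $V_0$ or contain $E$.*

*Proof.* By Rankin's trick and the divisor bound, at most $\mathcal H$ integral ideals of norm $H^{O(1)}$ are supported above the primes dividing $H$.

At $p\nmid H$ we have $L_p=(L\cap V_0)_p\oplus\mathcal O_{E,p}$. Apply (2.1), with $\xi=1$, for each $x_0$ in the projection of $L$. Only $\alpha\in H^{-2}\mathcal O_F$ with $|\sigma_i\alpha|\le X_i$ occur. For these, the primes $p\nmid H$ contribute at most $\mathcal H/L(1,\chi)$.

Let $f(x_0,\alpha)$ be the product of the densities at the primes $p\mid H$. For such $p$, the lattice $L_p$ is stable under $1+H^2\mathcal O_{F,p}$ acting on $E$. So $f$ is invariant under multiplying $\alpha$ by $1+4H^2\mathcal O_{F,p}$. Let $m$ be $4$ times the part of $N(H^2\alpha)$ supported on the primes of $H$. Then $f(x_0,\alpha)$ equals the mean $f_m(x_0,\alpha)$ of $f(x_0,\cdot)$ over $\alpha+m\prod_{p\mid H}\mathcal O_{F,p}$.

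There are at most $\mathcal H$ values of $m$. For each one, we sum $f_m\geq0$ over all $x_0$ and all $\alpha\in\mathcal O_F[1/H]$. We replace the cutoff at infinity by a nonnegative Schwartz majorant whose Fourier transform is supported in the dual box. By Poisson summation on $V_0\oplus F$, the sum is
$$\ll v(V)\sum_b\sum_\zeta|G(b,\zeta)|,\qquad G(b,\zeta)=\operatorname*{mean}_{x\in L}\ e\big(\operatorname{tr}_{F/\mathbb Q}(b\,x_E\bar x_E)+\zeta(x_0)\big).$$
Here $b\in m^{-1}\mathfrak d^{-1}$ with $|\sigma_ib|\le X_i^{-1}$, and $\zeta\in V_0^*$ with $|\zeta|\le1$.

Fix $b$. Let $P^\vee$ be the dual of $P$ for $\operatorname{tr}_{E/\mathbb Q}(x\bar y)$, and put $L_b=\{x\in L:bx_E\in P^\vee\}$. By (G), $|G|\le[L:L_b]^{-1/2}$, and the $\zeta$ with $G\neq0$ lie in one coset of $V_0^*\cap L_b^\vee$. By (M) and duality, their number is
$$\ll\max_{U\supset E}\frac{\operatorname{covol}(L_b)}{\operatorname{covol}(L_b\cap U)}.$$
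Thus the term $b$ contributes
$$\ll\max_{U\supset E}\ v(U)\,\frac{[L:L_b]^{1/2}}{I_U},\qquad I_U=[L\cap U:L_b\cap U].\tag{2.3}$$
For $b=0$ this is the required bound.

Let $b\ne0$, and let $\mathfrak b$ be the part of the fractional ideal $(b)$ above $H$. Write $U=U_0\oplus E$, and let $P_U$ be the projection of $L\cap U$ to $E$. Then $I_U=[P_U:P_U\cap b^{-1}P^\vee]$ and $[L:L_b]\le[P:P_U]\,I_U$. Comparing self-dual volumes at the primes dividing $H$ gives
$$I_U\ge\operatorname{vol}(\widehat P_U)\operatorname{vol}(\widehat P)\,N\mathfrak b^{-2}.$$
Also $v(U)\asymp v(U_0)\operatorname{vol}(\widehat P_U)\prod X_i$. Hence (2.3) is
$$\ll N\mathfrak b\prod X_i\cdot\max_{U_0\subset V_0}v(U_0).$$

Nonzero elements of $\mathfrak b$ have norm at least $N\mathfrak b$. So the box contains $O\big((N\mathfrak b\prod X_i)^{-1}\big)$ of them. Finally, at most $\mathcal H$ ideals $\mathfrak b$ occur. ∎

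**Corollary 2.2.** *If $v(U)\le\kappa\le1$ for all $U\supset E$, then*
$$\mathbb E_t\,\#\{x_E:\ x\in tL\smallsetminus V_0,\ |x|\le1\}\ll\mathcal H\,L(1,\chi)^{-1}\kappa^{1/n}.$$

*Proof.* Put $k=\lfloor\kappa^{-1/n}\rfloor$. Since $v(E)\ge H^{-O(1)}$, we have $k\le H^{O(1)}$. Let $n_0$ be the number of points of $L\cap V_0$ of norm at most $k$. Apply Theorem 2.1 to the norm $|\cdot|/2k$. By (M), the mean number of $x\in tL\smallsetminus V_0$ with $|x|\le2k$ is $\ll\mathcal H n_0/L(1,\chi)$.

Let $Y$ be the set being counted in the corollary. In a torsion-free group, the $k$-fold sumset of $Y\cup\{0\}$ has at least $k\,\#Y$ nonzero elements. Each is the projection of at least $n_0$ vectors of $tL$ of norm at most $2k$. Divide by $kn_0$. ∎

## 3. CM abelian surfaces

Let $A/\overline{\mathbb Q}$ be any principally polarized CM abelian surface, possibly a product, and define $\Delta$ as before. Let $\Lambda=H_1(A,\mathbb Z)$, with symplectic form $\langle\,,\rangle$.

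Let $V$ be the space of self-adjoint traceless endomorphisms of $\Lambda_{\mathbb Q}$. It carries the quadratic form $Q$ defined by $u^2=Q(u)$, with bilinear form $(\,,)$. On $L=V\cap\operatorname{End}\Lambda$, this form is $x_1^2+x_2x_3+x_4x_5$, so $[L^\vee:L]=2$. If $\langle e,e'\rangle=0$, then $e\wedge e':z\mapsto\langle e,z\rangle e'-\langle e',z\rangle e$ is an isotropic vector of $V$, and
$$(u,e\wedge e')=\pm\langle ue,e'\rangle.\tag{3.1}$$

Write $x=x^++x^-$ for the decomposition into $\mathbb C$-linear and antilinear parts, and put $|x|^2=Q(x^+)-Q(x^-)$. Put
$$V_0=V\cap\operatorname{End}^0(A),\qquad W=V_0^\perp,\qquad L_0=L\cap V_0,\qquad L_W=L\cap W.$$
The space $V_0$ is positive definite. By [Za], $E=\operatorname{End}_{\rm Hdg}(W)$ is a CM field and $\dim_EW=1$. Its degree is $2g$, where $g=1$ if $A$ is isogenous to the square of an elliptic curve, and $g=2$ otherwise. Identifying $W$ with $E$, we have $Q|_W=\operatorname{tr}_{F/\mathbb Q}q$ with $q(w)=\xi w\bar w$. We write $q(x)=q(x_W)$, and number the embeddings so that $\sigma_1q(x)=Q(x^-)$.

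The torus $T$ lies in $SO(V)=\mathrm{PGSp}_4$. So $t\in T(\mathbb A_f)$ defines a point $A_t\in\mathcal A_2$, with lattice $tL$. The reflex norm of this special point is $s\mapsto(s/\bar s)^{\pm1}$, which maps $\mathbb A_{E,f}^\times$ onto $T(\mathbb A_f)$ by Hilbert 90. By Shimura reciprocity, the mean over $\operatorname{Gal}(\overline{\mathbb Q}/\sigma_1E)$ is therefore $\mathbb E_t$. The numerical invariants used below depend only on the polarized Tate module and its endomorphisms, so all conjugates share them. It thus suffices to bound means $\mathbb E_t$.

Let $P$ be the projection of $L$ to $W$, and put $\mathfrak A=\mathcal O_EP$. Define an ideal $\mathfrak m$ of $F$ and numbers $D,\mathcal L$ by
$$\xi N_{E/F}\mathfrak A=4\,\mathfrak m^{-1}\mathfrak d^{-1},\qquad D=N(\mathfrak m\mathfrak d),\qquad\mathcal L=\log D.$$
The ideal $\xi N_{E/F}\mathfrak A$ is generated by $q(L)$. (At a split prime, choose $x,y\in P$ of minimal valuation at the two primes above it. One of $x,y,x+y$ is minimal at both.)

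We have $(\mathfrak m\mathfrak A,L)\subset4\mathbb Z$, hence
$$\mathfrak m\mathfrak A\subset2L.\tag{3.2}$$
It follows that $\mathfrak m$ is integral and divisible by $2$, and that $\Delta_W:=|\operatorname{disc}L_W|\asymp\operatorname{disc}L_0$ is $O(D^4)$.

If $\mathfrak p\nmid\mathfrak m$, then (3.2) shows that $\mathfrak A_{\mathfrak p}$ is an orthogonal direct summand of $\widehat L$. It is therefore self-dual, and $\mathfrak p$ is unramified in $E$. Since odd primes are tame in $E/F$, the conductor $C_\chi=|\operatorname{disc}E|/\operatorname{disc}F$ is $O(D)$.

**Lemma 3.1.** *There is $a\in\operatorname{End}(A)$, with eigenvalues $O(D^C)$, that generates the centre $K$ of $\operatorname{End}^0(A)$. It is skew-adjoint, and $\operatorname{ad}a$ kills $V_0$ and acts on $W$ as a generator of $E$. In particular $\Delta\ll D^C$.*

*Proof.* By Minkowski's theorem, $E$ has a purely imaginary integral generator $\beta$ with conjugates $O(D^C)$. By (3.2), $x\mapsto D\beta x_W$ is a skew Hodge endomorphism of $L$. Under $\mathfrak{sp}_4\simeq\mathfrak{so}(V)$, a fixed multiple of it is $\operatorname{ad}a$ with $a\in\mathfrak{sp}(\Lambda)\cap\operatorname{End}(A)$.

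If $a$ has eigenvalues $\pm a_1,\pm a_2$, then $\operatorname{ad}a$ has eigenvalues $0,\pm a_1\pm a_2$ on $V$. For $g=2$, it follows that $a$ has four distinct eigenvalues. For $g=1$, it follows that $a$ is a nonzero real multiple of the complex structure. In both cases $\mathbb Q[a]=K$. ∎

**From now on $D$ is large.** By Lemma 3.1, this excludes only bounded $\Delta$. Put
$$\Xi=\exp(C\mathcal L/\log\mathcal L)\,/\,L(1,\chi).$$

We verify (2.2) by the following criterion.

**(T)** Let $L'$ be an integral lattice in $V_0\oplus W'$, where $W'$ is an $E$-line with a form $\operatorname{tr}q$. Use the norm $|x|^2=Q(x_0)+\sum|\sigma_iq(x)|$. Suppose $\mathcal O_Ew\subset L'$ for some $0\neq w\in W'$ with $|w|\le D^{O(1)}$. Then (2.2) holds with $H\le D^{O(1)}$.

Indeed, identify $W'$ with $E$ using $w$. The lattice $\mathcal O_Ew$ has discriminant $D^{O(1)}$, and its dual contains the projection of $L'$. Also $2q(w)\in\mathfrak d^{-1}$, so its conjugates lie between $D^{-O(1)}$ and $D^{O(1)}$ in modulus.

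The criterion applies to $L$, with $w$ a shortest vector of $D\mathfrak A$.

## 4. The height

Write $h=h(A)$.

**Proposition 4.1.** *We have*
$$h\gg\mathcal L,\qquad L(1+1/\mathcal L,\chi)\ll\frac h{\mathcal L}\,L(1,\chi).$$
*Consequently $L(1,\chi)^{-1}\ll h\mathcal L$ and $\log\Xi\ll h/\log\mathcal L$.*

*Proof.* Choose a generator $\omega$ of $H^{2,0}(A)$ with coordinates in a Galois CM field. For an embedding of that field in $\mathbb C_p$, let $\|\cdot\|$ be the maximum norm attached to $H^2(A,\mathbb Z)$. Averaging over embeddings, put
$$h_0(A)=\frac12\sum_p\operatorname{mean}\ \log\frac{\|\omega\|\,\|\bar\omega\|}{|\omega\wedge\bar\omega|_p}.$$

*Step 1: a lower bound for $h_0$.* The lattice $L$ is the primitive part of $H^2(A,\mathbb Z)$. We may take $\omega$ to be the idempotent of $E\otimes\overline{\mathbb Q}$ attached to a suitable embedding $\sigma$. Then $(\omega,\bar\omega)=\sigma\xi$ and $(x,\omega)=\sigma(\xi\bar x_W)$. Since $\|\omega\|\ge\max_{x\in L}|(x,\omega)|_p$, the quotient above is at least $|\sigma(\xi\mathfrak A\bar{\mathfrak A})|_p$. Hence
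$$h_0(A)\ge\mathcal L/2g-O(1).\tag{4.1}$$

*Step 2: isogenies.* Let $f:A\to A_0$ be the isogeny given by $\Lambda\subset\mathcal O_K\Lambda$. Its degree $d$ is $O(D^C)$ by Lemma 3.1. Let $\Omega$ denote the lattice of invariant differentials of the abelian scheme over $\mathcal O_{\mathbb C_p}$. With $\omega=f^*\omega_0$, the definitions give
$$h(A)-h(A_0)=-\tfrac12\log d-\sum_p\operatorname{mean}\ \log|\det(f^*|\Omega)|_p,$$
$$h_0(A)-h_0(A_0)=\tfrac12\log d+\sum_p\operatorname{mean}\ \log\big(\|\bar\omega\|/\|\bar\omega_0\|\big).$$
Only primes $p\mid d$ contribute.

By Fargues [Fa], the cokernel of the functorial Hodge–Tate map $H^1(A,\mathbb Z)\otimes\mathcal O_{\mathbb C_p}\to\Omega$ is killed by $p^{1/(p-1)}$ for odd $p$, and by $4$ for $p=2$. The map is $K$-equivariant, so its kernel is the saturated lattice in the eigenspace $H^{0,1}$. Taking determinants,
$$\log|\det(f^*|\Omega)|_p=\log|d|_p-\log\big(\|\bar\omega\|/\|\bar\omega_0\|\big)+O\Big(\frac{\log p}p\Big).$$
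Since $\sum_{p\mid d}(\log p)/p\ll\log\mathcal L$, we get
$$h(A)-h_0(A)=h(A_0)-h_0(A_0)+O(\log\mathcal L).\tag{4.2}$$

*Step 3: maximal orders.* The surface $A_0$ has CM by the maximal order of $\widetilde K$, where $\widetilde K=K$ if $g=2$ and $\widetilde K=K\times K$ if $g=1$. Let $\tilde\chi$ be the quadratic character of $\widetilde K$ over its real subalgebra $\widetilde K^+$, and put $\widetilde C=\operatorname{disc}\widetilde K/\operatorname{disc}\widetilde K^+$. The norm-one torus of $K$ is isogenous to $T$, so $L(s,\tilde\chi)=L(s,\chi)^{2/g}$. We have
$$h(A_0)=\tfrac14\log\widetilde C+\tfrac12\frac{L'}L(1,\tilde\chi)+O(1).$$
If $A_0$ is a product, this is the Chowla–Selberg formula. If $A_0$ is simple, it is the averaged Colmez formula [AGHM, YZ], because the four CM types of $K$ are Galois conjugate.

We claim that $h_0(A_0)=\frac14\log\widetilde C$. The algebra $\mathcal O_{\widetilde K}\otimes\mathcal O_{\mathbb C_p}$ has a single generator $y$, since the residue field is infinite. The cohomology lattice is free of rank one over it. For the CM type $\Phi$, the number $|\omega_0\wedge\bar\omega_0|_p/\|\omega_0\|\|\bar\omega_0\|$ is therefore the modulus of the resultant $\prod_{\sigma\in\Phi,\sigma'\notin\Phi}(\sigma y-\sigma'y)$.

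We may average over all four types, since in the product case this modulus does not depend on $\Phi$. A pair $\{\sigma,\bar\sigma\}$ is always separated by $\Phi$, and any other pair is separated half the time. So the mean valuation of the resultant is one quarter of that of $\operatorname{disc}(\widetilde K)\,N\operatorname{disc}(\widetilde K/\widetilde K^+)=\widetilde C^2$. This proves the claim.

With (4.1) and (4.2) we obtain
$$g\,h\ge\tfrac12\mathcal L+\frac{L'}L(1,\chi)-O(\log\mathcal L).\tag{4.3}$$

*Step 4: zeros* (compare [Co]). For $1\le s\le2$, summing over the nontrivial zeros $\varrho$,
$$S(s):=\sum_\varrho\operatorname{Re}\frac1{s-\varrho}=\tfrac12\log C_\chi+\frac{L'}L(s,\chi)+O(1).$$
Pairing $\varrho$ with $1-\bar\varrho$ gives
$$2S(1)\ge\sum_\varrho\frac1{1+(\operatorname{Im}\varrho)^2}\ge\tfrac12S(2)=\tfrac14\log C_\chi-O(1).$$
By (4.3), $gh\ge\frac12\log(D/C_\chi)+S(1)-O(\log\mathcal L)$. Since $C_\chi\ll D$, we get $h\gg\mathcal L$ and $S(1)\ll h$.

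By [St, Lemma 3], at most one zero $\beta$ lies within $c/\mathcal L$ of $1$, and it is real. For $1\le s\le1+1/\mathcal L$, the other zeros contribute $O(S(1+1/\mathcal L))=O(\mathcal L)$ to $S(s)$. Integrating,
$$\frac{L(1+1/\mathcal L,\chi)}{L(1,\chi)}\ll1+\frac1{\mathcal L(1-\beta)}\le1+\frac{S(1)}{\mathcal L}\ll\frac h{\mathcal L}.$$
The term involving $\beta$ is omitted if there is no such zero. The last assertions follow from $L(1+1/\mathcal L,\chi)\gg\mathcal L^{-2}$. ∎

## 5. Proximity at a single place

Let $\lambda_\infty(A)$ be the supremum of $2$ and the numbers $-\log|u^-|$, for $u\in L\smallsetminus V_0$ with $Q(u)=1$.

For a prime $p$ and $s\ge2$, put $I_s=\{z\in\mathcal O_{\mathbb C_p}:|z|_p\le e^{-s}\}$. Let $L_s$ be the lattice of traceless symmetric endomorphisms of $A\bmod I_s$. It is positive definite and contains $L_0$. Let $\lambda_p(A)$ be the supremum of $2$ and those $s$ for which $L_s\smallsetminus V_0$ contains a vector $u$ with $Q(u)=1$.

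The ideal $I_s$ has topologically nilpotent divided powers. By Serre–Tate and Grothendieck–Messing theory [Me], $L_s$ acts on the integral de Rham homology of $A/\mathcal O_{\mathbb C_p}$ and preserves the Hodge filtration modulo $I_s$. An element lifts to $A$ if it preserves the filtration exactly. In particular,
$$L_s\cap V_0=L_0.\tag{5.1}$$

**Theorem 5.1.** *Uniformly in $p\le\infty$, we have $\mathbb E\,\lambda_p\ll h/\log\mathcal L$.*

*Proof.* We show that the proportion of $t$ with $\lambda_p(A_t)>s$ is $O(\Xi e^{-s/10})$ for $s\ge2$. Integration then gives $\mathbb E\lambda_p\ll1+\log\Xi$, and Proposition 4.1 applies. Replacing $A$ by a member of its orbit, we may assume $\lambda_p(A)>s$. Let $u$ be a vector witnessing this.

*The case $p=\infty$.* The nonzero number $q(u)\in\mathfrak m^{-1}\mathfrak d^{-1}$ has bounded conjugates, so $e^{2s}\ll D$. Thus (2.2) holds with $H\le D^{O(1)}$ for the norm whose square is $\frac13(|x^+|^2+e^{2s}|x^-|^2)$. For $U\supset W$ we have
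$$v(U)\ll e^{-2s}|\operatorname{disc}(L\cap U)|^{-1/2}\le e^{-2s}.$$
Apply Corollary 2.2.

*The case $p<\infty$.* Write $V'=L_s\otimes\mathbb Q=V_0\oplus W'$. The space $W'$ is nonzero and stable under $\operatorname{ad}a$, and $W'\otimes\mathbb Q_\ell$ embeds in $W\otimes\mathbb Q_\ell$ for $\ell\ne p$. So $W'$ is an $E$-line. By rigidity of quasi-isogenies, $L_s\otimes\mathbb Z_\ell=L\otimes\mathbb Z_\ell$. Criterion (T) applies to $L_s$, with $w=[\mathcal O_E:\mathbb Z[\operatorname{ad}a|_W]]\cdot[a,u]$.

For $t\in T(\mathbb A_f^p)$, the surfaces $A$ and $A_t$ are related by a prime-to-$p$ quasi-isogeny. Hence $L_s(A_t)=tL_s$. The torus $T$ is a rational variety, so it satisfies weak approximation, and such $t$ represent all classes in the mean $\mathbb E_t$. By Corollary 2.2, it now suffices to prove
$$\operatorname{disc}(L_s\cap U)\ge e^s\qquad\text{for }W'\subset U\subset V'.\tag{5.2}$$

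By dimension, $V'\otimes\mathbb C_p$ is the whole space of traceless self-adjoint operators on de Rham homology. Let $f_1,f_2$ be a basis of the integral Hodge filtration, and put $\omega=f_1\wedge f_2$. This is a primitive integral operator. By (3.1), $(\omega,V_0)=0$ and $(\omega,L_s)\subset I_s$.

Thus $\omega=\sum c_iu_i$, where $(u_i)$ is a basis of $L_s\cap U$. Primitivity forces $\max|c_i|_p\ge1$. The Gram matrix of $(u_i)$ sends $(c_i)$ to a vector with entries in $I_s$. By Cramer's rule its determinant lies in $I_s$. The determinant is a positive integer, which proves (5.2). ∎

Let $Z=(z_{ij})$ be a period matrix of $A$. Consider the involution $\operatorname{diag}(1,-1,1,-1)$ and the involution exchanging the two hyperbolic planes of $\Lambda$. Both lie in $L$ and have $Q=1$. By (3.1), their antilinear parts have respective sizes
$$\asymp|z_{12}|\,(\det\operatorname{Im}Z)^{-1/2}\qquad\text{and}\qquad\asymp|z_{11}-z_{22}|\,(\det\operatorname{Im}Z)^{-1/2}.\tag{5.3}$$

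For a CM elliptic curve $\mathcal E$, let $y(\mathcal E)$ be the imaginary part of its reduced period. Since $j=j(\mathcal E)$ is integral, its Weil height satisfies [Si]
$$h(j)=2\pi\,\mathbb E\,y(\mathcal E)+O(1),\qquad-O(1)\le h(j)-12h(\mathcal E)\le O(\log(2+h(j))).\tag{5.4}$$

**Proof of Theorem B.** Take $A=\mathcal E_1\times\mathcal E_2$ with $j(\mathcal E_i)=j_i$. Then $\Delta\ge\max|d_i|$.

Let $\delta$ be the hyperbolic distance between the two points of the modular curve. The $q$-expansion of $j$, and the fact that $j$ ramifies to order at most three, give
$$|j_1-j_2|\gg\max(1,|j_1|,|j_2|)\min(1,\delta)^3 .$$
By (5.3) and (5.4), $\mathbb E\log|j_1-j_2|\ge6h-O(\mathbb E\lambda_\infty)$.

If $-\log|j_1-j_2|_p=12s$ with $s\geq2$, then there is an isomorphism $\phi:\mathcal E_1\to\mathcal E_2$ modulo $I_s$ [GZ, Prop. 2.3]. The involution $\left(\begin{smallmatrix}0&\phi^{-1}\\ \phi&0\end{smallmatrix}\right)$ lies in $L_s$. It is not in $V_0$, by (5.1), since $j_1\ne j_2$. So $-\log|j_1-j_2|_p\le12\lambda_p$ in all cases.

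Suppose $k$ primes divide the norm of $j_1-j_2$. The product formula and Theorem 5.1 give $h\ll(k+1)h/\log\mathcal L$. Lemma 3.1 finishes the proof. ∎

## 6. Short isotropic vectors

Near the boundary of $\mathcal A_2$ we cannot afford the factor $\Xi$. Let $m_1\le m_2$ be the first two successive minima of $L_0$, with $m_2=\infty$ if $g=2$. Put
$$\rho=\mathcal L^{-1/4},\qquad\Theta(A)=\#\{x\in L:0<|x|\le\rho\}.$$
These vectors are isotropic, since $Q$ is integral. In particular they are not in $V_0$.

**Proposition 6.1.** $\ \mathbb E\,\Theta\ll h\,\mathcal L^\varepsilon\big(\rho^3+\rho^2m_1^{-1/2}+\rho\,m_2^{-1/3}\big)$.

The proof occupies this section. Put $R=D^\eta$, where $\eta>0$ is a small absolute constant. We use freely that $\prod_{p\mid k}(1+C/p)\ll\mathcal L^\varepsilon$ for $k\le D^{O(1)}$.

### 6.1. Truncation at the primes dividing $\mathfrak m$

For $\alpha\in F^\times$, put $\mathfrak n(\alpha)=\alpha\mathfrak m\mathfrak d$, and let $\mathfrak c(\alpha)$ be its part at the primes dividing $\mathfrak m$. For an integral ideal $\mathfrak C$ of $E$ supported above $\mathfrak m$, put
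$$L_{\mathfrak C}=\{x\in L:x_W\in\mathfrak C\mathfrak A\}.$$
Let $U\supset W$ and $d=|\operatorname{disc}(L_{\mathfrak C}\cap U)|$. Then $d$ times the projection of $L$ to $U$ lies in $L_{\mathfrak C}$. Hence
$$d\in\mathfrak C,\qquad\text{and so}\qquad d^4\ge N\mathfrak C.\tag{6.1}$$

Let $x\in tL$ with $0<|x|\le\rho$. Then $\mathfrak n(q(x))$ is integral of norm at most $D$. Let $\mathfrak C$ be the part of $(t^{-1}x_W)\mathfrak A^{-1}$ above $\mathfrak m$. Then $x\in tL_{\mathfrak C}$ and $\mathfrak c(q(x))=4N_{E/F}\mathfrak C$. There are $D^{o(1)}$ possible $\mathfrak C$, criterion (T) applies to each $L_{\mathfrak C}$, and $x$ is determined by $x_W$. By (6.1) and Corollary 2.2, the vectors with $N\mathfrak c(q(x))>R$ contribute
$$\ll D^{o(1)}\,\Xi\,R^{-1/40}\ll hD^{-c}$$
to $\mathbb E\Theta$. This is negligible.

By (2.1), the other vectors contribute
$$\ll\frac{\mathcal L^\varepsilon\,\Sigma}{L(1,\chi)},\qquad\Sigma=\sum_{\substack{x_0\in\Gamma\\ |x_0|\le\rho}}\ \sum_{\substack{|\sigma_i\alpha|\le\rho^2\\ N\mathfrak c(\alpha)\le R}}f(x_0,\alpha)\,r_\chi(\mathfrak n(\alpha)).$$
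Here $\Gamma$ is the projection of $L$ to $V_0$, and $\alpha\neq0$ has $\mathfrak n(\alpha)$ integral. The function $f$ is the joint density at the primes dividing $\mathfrak m$, with Lebesgue measure used at infinity. For a completely multiplicative $\psi$ we write
$$r_\psi(\mathfrak a)=\sum_{\mathfrak q\mid\mathfrak a,\ (\mathfrak q,\mathfrak m)=1}\psi(\mathfrak q).$$
By (3.2), $\widehat L$ is stable under $1+\mathfrak m$ acting on $W$ at these primes. Taking squares gives
$$f(x_0,\cdot)\text{ is constant on }\alpha(1+4\mathfrak m)=\alpha+4\mathfrak c(\alpha)\mathfrak d^{-1},\tag{6.2}$$
where the ideals are completed at the primes dividing $\mathfrak m$.

Put $z=D^{1/(\varepsilon\log\mathcal L)}$. Call an ideal *smooth* if it is prime to $\mathfrak m$ and its prime factors have norm at most $z$. Put
$$\Pi=\sum_{\mathfrak q\ \rm smooth}\chi(\mathfrak q)/N\mathfrak q .$$
By Mertens' estimates, $\mathcal L^{-2}\ll\Pi\ll\mathcal L^\varepsilon L(1+1/\mathcal L,\chi)$. By Proposition 4.1, it remains to prove
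$$\Sigma\ll\mathcal L^{1+O(\varepsilon)}\,\Pi\,\big(\rho^3+\rho^2m_1^{-1/2}+\rho\,m_2^{-1/3}\big).\tag{6.3}$$

### 6.2. A majorant

The next lemma is in the spirit of Erdős [Er]. Let $\psi$ be completely multiplicative with values in $\{0,\pm1\}$. For smooth $\mathfrak q$ put
$$\nu_{\mathfrak q}=\psi(\mathfrak q)\ \ \text{if }N\mathfrak q\le R,\qquad\nu_{\mathfrak q}=2\tau(\mathfrak q)^{1/\eta}\ \ \text{if }R<N\mathfrak q\le R^3.$$
Put $\nu_{\mathfrak q}=0$ in all other cases, and let $\nu(\mathfrak a)=\sum_{\mathfrak q\mid\mathfrak a}\nu_{\mathfrak q}$.

**Lemma 6.2.**

(a) *We have $\nu\ge0$, and $r_\psi(\mathfrak a)\le\mathcal L^\varepsilon\nu(\mathfrak a)$ if $N\mathfrak a\le D$.*

(b) *Let $\gamma\ge0$ be multiplicative on ideals of coprime norms. Suppose $\gamma(\mathfrak q)\ll\min(p^{-1},N\mathfrak q^{-1/4})$ whenever $N\mathfrak q>1$ is a power of $p$. Then*
$$\sum_{\mathfrak q\ \rm smooth}|\nu_{\mathfrak q}-\psi(\mathfrak q)|\,\gamma(\mathfrak q)\ll\mathcal L^{-10}.$$

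*Proof.* (a) Let $\mathfrak a'$ be the smooth part of $\mathfrak a$. If $N\mathfrak a'\le R$, then $\nu(\mathfrak a)=r_\psi(\mathfrak a')\ge0$. Otherwise, each divisor of $\mathfrak a'$ of norm at most $R$ divides one of norm in $(R,Rz]$. Hence
$$\nu(\mathfrak a)\ge\sum_{\mathfrak q\mid\mathfrak a',\ R<N\mathfrak q\le R^3}\tau(\mathfrak q)^{1/\eta}.$$
If $N\mathfrak a\le D$, then $\mathfrak a'$ is a product of at most $1/\eta$ ideals with norms in $(R,R^3]$, so this sum is at least $\tau(\mathfrak a')$. Also $\mathfrak a$ has at most $\varepsilon\log\mathcal L$ prime factors of norm exceeding $z$. So $r_\psi(\mathfrak a)\le\mathcal L^\varepsilon r_\psi(\mathfrak a')$.

(b) Use Rankin's trick with exponent $B/\log z$. The sum is at most
$$3R^{-B/\log z}\sum_{\mathfrak q\ \rm smooth}\tau(\mathfrak q)^{1/\eta}\gamma(\mathfrak q)N\mathfrak q^{B/\log z}\ll_B\mathcal L^{-B\eta\varepsilon+C},$$
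with $C$ independent of $B$. Take $B$ large. ∎

### 6.3. The case $g=2$

Here $V_0$ is a line and $\Delta_W\asymp m_1^2$. For $b\in F$ put $q_b(x)=\operatorname{tr}(b\,q(x))$. Let $L'\subset L$ be a sublattice, and let $x\in L'$ project to $x_0\in V_0$. Put
$$G_{L'}(x_0,b)=|\operatorname{disc}(L'\cap W)|^{-1/2}\operatorname*{mean}_{y\in L'\cap W}e(q_b(x+y)).$$
Set this equal to $0$ if there is no such $x$.

**Lemma 6.3.** *Let $Y\ge2$ and $b\in F\smallsetminus\mathbb Q$. Suppose that $|\sigma_ib|\le Y$ and that $kb\in\mathcal O_F$ for some positive integer $k\le Y$. If*
$$\Big|\sum_{|x_0|\le\rho}G_{L_{\mathfrak C}}(x_0,b)\Big|\ge1/Y$$
*for some $\mathfrak C$, then $D\le Y^{O(1)}$.*

*Proof.* Call a quantity *small* if it is at most $Y^{O(1)}$. The discriminant of $\mathbb Z[kb]$ is small. Put
$$L'=L_{\mathfrak C},\qquad M=L'\cap W,\qquad\delta=|\operatorname{disc}M|,\qquad d=|\operatorname{disc}L'|,$$
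and write $L'=M\oplus\mathbb Zx$. The component $x_0$ satisfies $(x_0,x_0)=d/\delta$. So the sum in the lemma is
$$\delta^{-1/2}\sum_{|r|\le r_1}g(r),\qquad g(r)=\operatorname*{mean}_{y\in M}e(q_b(rx+y)),\qquad r_1\ll(\delta/d)^{1/2}.$$
Thus $d$ or $\delta$ is small. By (6.1), $\delta L\subset L'$, so $d$ is small in either case. Some $|g(r)|$ is $\gg1/Y$. By (G), the index $k_1$ of $M\cap b^{-1}M^\vee$ in $M$ is small.

We show that $\delta$ is small. Let $r_0$ be the order of the character $y\mapsto e((bx_W,y))$ on $M\cap b^{-1}M^\vee$. By (G), $g$ is supported on one class modulo $r_0$. So $\delta$ or $r_0$ is small, and we may assume the latter.

Put $k_2=2k_1r_0$ and $\vartheta=q_b(x)$. Then $k_2(bx_W,M)\subset\mathbb Z$. So $g(r)$ is $e(r^2\vartheta)$ times a function of $r\bmod k_2$ that is bounded by $1$. Apply Weyl's inequality [GT, Prop. 4.3] on one residue class. It gives a small integer $k_3\ge1$ with $\|k_3\vartheta\|_{\mathbb R/\mathbb Z}\le Y^{O(1)}/\delta$. Since $\delta x_W\in M$, we also have $2k_2\delta\vartheta\in\mathbb Z$. Hence, with $k_4=2k_2k_3$,
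$$k_4\,q_b(x)\in\mathbb Z+s/\delta\quad\text{for a small integer }s,\qquad 2q_1(x)\in\mathbb Z-d/\delta .$$

Put $b'=k_4db+2s$, which is nonzero. The form $q_{b'}$ is integral at $x$, on $M$, and in the cross terms. So it is integral on $L'$. If $P'$ is the projection of $L'$ to $W$, this gives $b'P'\subset L'^\vee\cap W\subset d^{-1}M$. Comparing covolumes,
$$\delta/d\le[P':M]\le d^4N(b')^2.$$
So $\delta$ is small.

Now $\delta P\subset M$, so $2k_1\delta^2q_b$ and $2k_1\delta^2q_1$ are integral on $L$. Thus $2k_1\delta^2q(L)$ lies in the trace dual of $\mathbb Z[kb]$. Since $q(L)$ generates $4\mathfrak m^{-1}\mathfrak d^{-1}$, the number $D$ is small. ∎

We now prove (6.3) for $g=2$. In $\Sigma$, replace $r_\chi$ by $\mathcal L^\varepsilon\nu$, with $\psi=\chi$. Replace the cutoff on $\alpha$ by a Schwartz majorant $k\ge0$ such that $|\hat k|\ll\rho^4$ and $\hat k$ is supported in $|\sigma_ib|\le\rho^{-2}$.

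Let $\mathfrak e(b)$ be the part of the denominator ideal of $b$ that is prime to $\mathfrak m$. Poisson summation in $\alpha$ gives
$$\Sigma\le\mathcal L^\varepsilon\sum_{N\mathfrak c\le R}\ \sum_{b\in F}\hat k(b)\,\hat\nu(b)\sum_{|x_0|\le\rho}\hat f_{\mathfrak c}(x_0,b),\qquad\hat\nu(b)=\sum_{\mathfrak e(b)\mid\mathfrak q}\frac{\nu_{\mathfrak q}}{N\mathfrak q}.$$
Here $f_{\mathfrak c}$ is the restriction of $f$ to the set $\mathfrak c(\alpha)=\mathfrak c$. By (6.2), only $b\in(4\mathfrak c\mathfrak q)^{-1}$ with $N\mathfrak q\le R^3$ occur. The Gauss integrals at the primes not dividing $\mathfrak m$ have product $\chi(\mathfrak e(b))/N\mathfrak e(b)$. Therefore
$$\hat f(x_0,b)=\chi(\mathfrak e(b))\,N\mathfrak e(b)\,G_L(x_0,b).$$
By Möbius inversion, $\hat f_{\mathfrak c}$ is a signed sum of $D^{o(1)}$ such expressions, with $L$ replaced by lattices $L_{\mathfrak C}$.

*Terms with $b\notin\mathbb Q$.* There are $R^{O(1)}$ of these, with denominators and conjugates $R^{O(1)}$. By Lemma 6.3, they total $O(R^{O(1)}D^{-c})$ with $c$ independent of $\eta$. This is negligible if $\eta$ is small.

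*Terms with $b\in\mathbb Q$.* Let $m$ be a common denominator. By Poisson summation, $\sum_{b\in m^{-1}\mathbb Z}\hat k(b)e(bs)\ge0$ for all real $s$. Since $\nu\ge0$ and $\sum f_{\mathfrak c}\le f$, replacing $\sum\hat f_{\mathfrak c}$ by $\hat f$ can only increase the sum over $b\in m^{-1}\mathbb Z$. We make this replacement and then take absolute values.

The group $L_W^\vee/L_W$ has the cyclic subgroup $P/L_W\simeq\Gamma/L_0$ of index at most two. Let $b\in\mathbb Q$ have denominator $d$. By (G),
$$|G_L(x_0,b)|\ll\Delta_W^{-1/2}d^{-2}(d,\Delta_W)^{1/2},$$
and $G_L(\cdot,b)$ is supported on a subgroup of $\Gamma$ of index $\gg(d,\Delta_W)$. A generator of $\Gamma$ has length $\asymp\Delta_W^{-1/2}$. There are $O(d\rho^{-2})$ relevant $b$ with denominator $d$. So the rational terms contribute
$$\ll\mathcal L^\varepsilon\rho^2\sum_{d\ge1}\frac1d\Big(\rho+\frac{(d,\Delta_W)^{1/2}}{\Delta_W^{1/2}}\Big)N\mathfrak e(1/d)\,|\hat\nu(1/d)|.\tag{6.4}$$

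First replace $\nu_{\mathfrak q}$ by $\chi(\mathfrak q)$ for all smooth $\mathfrak q$. Then $N\mathfrak e\,|\hat\nu|$ becomes $\Pi$ or $0$. It is $0$ unless every prime of $d$ divides $D$ or is at most $z$. So (6.4) becomes
$$\ll\mathcal L^{1+2\varepsilon}\,\Pi\,\big(\rho^3+\rho^2\Delta_W^{-1/4}\big).$$

To bound the error in this replacement, note that
$$\frac1{N\mathfrak q}\sum_{d:\ \mathfrak e(1/d)\mid\mathfrak q}\frac{N\mathfrak e(1/d)}d\ll\mathcal L^\varepsilon\gamma(\mathfrak q),$$
where $\gamma$ is the product of the Euler factors at the primes dividing $N\mathfrak q$. We have $\gamma(\mathfrak q)\le2/p$ if $N\mathfrak q=p$, and $\gamma(\mathfrak q)\le(i+1)p^{-i/2}$ if $N\mathfrak q=p^i$. By Lemma 6.2(b), the error is $O(\mathcal L^{-9})$. This proves (6.3) for $g=2$.

### 6.4. The case $g=1$

Now $F=\mathbb Q$ and $\mathfrak m=(D)$. Since $P\subset L_W^\vee$, we have $D\mid8\Delta_W$. The lattice $\Gamma$ has rank three and covolume $\asymp\Delta_W^{-1/2}$. So a shortest vector $v\in\Gamma$ has $|v|\ll D^{-1/6}$. In $\Sigma$ we have $\alpha=-Q(x_0)$, and $\mathfrak n(\alpha)$ is generated by $n(x_0)=DQ(x_0)\in4\mathbb Z$. We sum along lines parallel to $v$.

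Put $U=W\oplus\mathbb Qv$, $M=L\cap U$ and $M'=L\cap U^\perp$. Then
$$\Delta_M:=|\operatorname{disc}M|=2\Delta_W|v|^2\asymp\operatorname{disc}M'.$$
Let $\mu$ be the length of a shortest vector of $M'$, and let $c_M$ be the positive generator of $(M',M')$. Then
$$\mu\ge m_1,\qquad c_M\le2\mu^2\ll\Delta_M^{1/2},\qquad m_2^2\ll\Delta_M\ll D^4.\tag{6.5}$$

The lines are indexed by $\ell\in\Gamma'$, the projection of $L$ to $U^\perp$. This lattice has index at most two in $M'^\vee$. For $x\in L$ above $\ell$, let $\mathfrak S_p(\ell)$ be the $p$-adic density of zeros of $Q$ on $x+M$:
$$\mathfrak S_p(\ell)=\sum_{i\ge0}T_i,\qquad T_i=\sum_{a\in(\mathbb Z/p^i)^\times}\ \operatorname*{mean}_{y\in M}\ e\big(aQ(x+y)/p^i\big).$$

**Lemma 6.4.** *Let $p^j$ be the exact power of $p$ dividing $\ell$ in $\Gamma'$, with $j=\infty$ if $\ell=0$. Put $j'=\min(j,\operatorname{ord}_p\Delta_M)$. If $j'=0$, then $\mathfrak S_p(\ell)\le1+O(1/p)$. In general,*
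$$\mathfrak S_p(\ell)\ll(j'+1)\,(p^j,c_M)^{1/2}.$$

*Proof.* Let $p$ be odd, and work over $\mathbb Z_p$, where $L$ is unimodular. The elementary divisors of $M'$ are $p^{a_1},p^{a_2}$, with $a_1=\operatorname{ord}_pc_M\le a_2$. Those of $M$ are $1,p^{a_1},p^{a_2}$. By (G),
$$|T_i|\le p^{(\min(i,a_1)-\max(0,i-a_2))/2},$$
and $T_i=0$ unless $\ell\in M'+p^i\Gamma'$. As $M'\subset p^{a_1}\Gamma'$, nonvanishing forces $\min(i,a_1)\le j$. This proves the general bound when $a_1+a_2\le2j$.

Suppose $a_1+a_2>2j$, and put $s=2j+1$. We claim that no $x$ above $\ell$ satisfies both $Q(x)\equiv0$ and $(x,M)\equiv0\pmod{p^s}$. Otherwise $x\equiv u\pmod{p^sL}$ for some $u\in M'$. Then $p^s\mid Q(u)$, and $\operatorname{ord}_p(u,u')=j$ for some $u'\in M'$. The Gram determinant of $u,u'$ has valuation $2j<a_1+a_2$, a contradiction. By Hensel's lemma, $T_i=0$ for $i\ge2s$. The general bound follows.

If $p\nmid\Delta_M$, the quadric has $p^2+O(p)$ points modulo $p$. So $T_1=O(1/p)$, while $|T_i|\le p^{-i/2}$ for $i\geq2$.

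If $p\mid\Delta_M$ and $j=0$, the quadric is smooth modulo $p$ by the claim, and $\mathfrak S_p=1+T_1$. If $T_1\ne0$, then $a_1=0$, and the equation modulo $p$ sets a nondegenerate binary form equal to a constant. The constant is nonzero by smoothness, so $|T_1|=1/p$.

For $p=2$ only the general bound is needed. Since $[L^\vee:L]=2$, the same argument applies with every exponent changed by $O(1)$. ∎

Write $f(x_0,\alpha)=\Delta_W^{-1/2}\prod_{p\mid D}\delta_p(x_0)$, where $\delta_p(x_0)$ is the $p$-adic density of zeros of $Q$ on the coset of $L_W$ above $x_0$. By (6.2), this density can be computed modulo the $p$-part of $4n(x_0)$. In particular $\delta_p(x_0)=1$ if $p\nmid n(x_0)$.

For a positive integer $\mathfrak c$ composed of primes dividing $D$, put
$$\delta_{\mathfrak c}(x_0)=\prod_{p\mid\mathfrak c}\delta_p(x_0)\,\mathbf 1[\operatorname{ord}_pn(x_0)=\operatorname{ord}_p\mathfrak c].$$
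This function is periodic modulo $4\mathfrak c^2\Gamma$.

Fix a line $x_0=x^*+kv$, $k\in\mathbb Z$, with index $\ell$. Write $n(x_0)=\kappa\,n_0(k)$, where $n_0\in\mathbb Z[k]$ is primitive. Let $\kappa'$ be the part of $\kappa$ prime to $D$. For $p\nmid D$, the lattice $\Gamma_p$ is unimodular of rank three, so it has no totally isotropic plane modulo $p$. It follows that $\operatorname{ord}_p\kappa\le\min(2j,\operatorname{ord}_p\Delta_M)\le2j'$.

Let $\psi(p)=1$ if $\chi(p)=1$, and $\psi(p)=0$ otherwise. Let $\nu$ be the corresponding majorant. Then $r_\chi(n)\le\tau(\kappa')r_\psi(n_0)$. So on this line the summand of $\Sigma$ is at most
$$\mathcal L^\varepsilon\Delta_W^{-1/2}\tau(\kappa')\sum_{\mathfrak c\le R}\delta_{\mathfrak c}(x_0)\,\nu(n_0(k)),$$
where $\mathfrak c$ is divisible by every prime dividing $(\kappa,D)$.

The variable $k$ lies in an interval of length $2\rho/|v|\ge D^{1/7}$. After expanding $\nu$, there are $R^{O(1)}$ terms, each of size and period $R^{O(1)}$. So for small $\eta$ we may replace the average over the interval by the mean over $k\in\widehat{\mathbb Z}$, with error $O(D^{-c})$. In that mean, $\delta_{\mathfrak c}$ and $\nu$ are independent.

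For $p\nmid\kappa$, the probability that $p\mid n$ is at most $2/p$. By Fatou's lemma, the mean of $\delta_p$ along the line is at most $\mathfrak S_p(\ell)$. Hence
$$\sum_{\mathfrak c}\operatorname{mean}\delta_{\mathfrak c}\le\prod_{p\mid D}\big(\mathfrak S_p(\ell)+2/p\big).$$

Factor $n_0$ into primitive linear forms over $\overline{\mathbb Z}_p$. This shows that the probability $\gamma(p^i)$ that $p^i\mid n_0(k)$ is $\ll\min(p^{-1},p^{-i/2})$, and that $\sum_{i\ge1}\gamma(p^i)\le2/(p-1)$. By Lemma 6.2(b),
$$\operatorname{mean}\nu(n_0(k))\le\prod_{p\le z,\ p\nmid D,\ \chi(p)=1}(1-1/p)^{-2}+O(\mathcal L^{-10})\ll\mathcal L\,\Pi .$$
Therefore
$$\Sigma\ll\mathcal L^{1+O(\varepsilon)}\,\Pi\,\rho\,\Delta_M^{-1/2}\sum_{\ell\in\Gamma',\ |\ell|\le\rho}\Psi(\ell),$$
where, by Lemma 6.4, we may take $\Psi(0)=\Delta_M^\varepsilon c_M^{1/2}$ and
$$\Psi(\ell)=\sum_{d:\ \ell\in d\Gamma'}\tau(d)^C(d,c_M)^{1/2}\qquad(\ell\ne0).$$
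Here $d$ runs over the integers composed of primes dividing $\Delta_M$.

The dual of a plane lattice is a rotated rescaling of it. So $\Gamma'$ has covolume $\asymp\Delta_M^{-1/2}$ and minimum $\asymp\mu\Delta_M^{-1/2}$. Thus
$$\#\{0\ne\ell\in d\Gamma':|\ell|\le\rho\}\ll\Delta_M^{1/2}\Big(\frac{\rho^2}{d^2}+\frac\rho{d\mu}\Big).$$
Summing over $d$,
$$\rho\,\Delta_M^{-1/2}\sum_\ell\Psi(\ell)\ll\rho^3+\mathcal L^\varepsilon\rho^2c_M^\varepsilon\mu^{-1}+\rho\,\Delta_M^{-1/2+\varepsilon}c_M^{1/2}.$$
By (6.5), this gives (6.3). Proposition 6.1 is proved. ∎

## 7. Proof of Theorem A

Let $A=\operatorname{Jac}X$. Suppose $\theta_p(X)=s\ge2$. Modulo $I_s$, the stable model is two elliptic curves glued along a section, so $A\bmod I_s$ is a polarized product. The involution $(1,-1)$ lies in $L_s$. It cannot lift, since $A$ is not a polarized product. By (5.1),
$$\theta_p\le\lambda_p.\tag{7.1}$$
Theorem 5.1 now gives the stated bound for $\mathbb E\theta_p$. The bound for $\#\mathrm{Bad}(X)$ will follow from Theorem 5.1 and Lemma 3.1 once we prove
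$$h\ll\mathbb E\lambda_\infty+\sum_p\mathbb E\theta_p.\tag{7.2}$$

For each conjugate of $A$, let $Z$ be a Siegel-reduced period matrix. Put $y_i=\operatorname{Im}z_{ii}$, so that $1\ll y_1\le y_2$. The relation $10\lambda=\delta_0+2\delta_1$ on $\overline{\mathcal M}_2$ gives the height formula [Ue; HP, §4]
$$10h=2\sum_p\mathbb E\theta_p-\mathbb E\log\big(|\chi_{10}(Z)|(\det\operatorname{Im}Z)^5\big)+O(1).\tag{7.3}$$
On the Siegel fundamental domain one has [HP, §5]
$$|\chi_{10}(Z)|\gg\min(1,|z_{12}|)^2e^{-2\pi(y_1+y_2)}.$$
Since $A$ is a Jacobian, $z_{12}\ne0$. By (5.3),
$$10h\le2\sum_p\mathbb E\theta_p+B+O(\mathbb E\lambda_\infty),\qquad B:=2\pi\,\mathbb E(y_1+y_2).\tag{7.4}$$
We show that $B\le9h$ away from finitely many modular curves, and then treat those curves directly.

### 7.1. Geometry near the boundary

Let $e_1,e_2\in\Lambda$ be the periods whose Gram matrix for the Riemann form is $(\operatorname{Im}Z)^{-1}$. They are nearly orthogonal, they satisfy $\langle e_1,e_2\rangle=0$, and
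$$1/y_i\le|e_i|^2\le4/(3y_i).$$

For an elliptic curve $\mathcal E\subset A$, let $\deg\mathcal E$ be the degree of the polarization on it. We have $\deg\mathcal E\ge2$, since $A$ is not a polarized product. If $e_i\in H_1(\mathcal E)$, then $|e_i|^2\ge\deg\mathcal E/y(\mathcal E)$, and so
$$y_i\le\frac43\cdot\frac{y(\mathcal E)}{\deg\mathcal E}.\tag{7.5}$$

Put $\bar y=(y_1y_2)^{1/2}$. The lattice $J=e_2\wedge(\Lambda\cap e_2^\perp)\subset L$, with $\perp$ taken for the symplectic form, has rank two and covolume $\asymp|e_2|^2\asymp1/y_2$. It has a basis $x=e_1\wedge e_2,\ x'$ with
$$|x|\asymp1/\bar y,\qquad|x'|\asymp\bar y/y_2\gg|x|.$$
Counting points of $\mathbb Zx$ and of $J$ in the ball of radius $\rho$ gives
$$\bar y\ll\rho^{-1}(1+\Theta),\qquad y_2\ll\rho^{-2}(1+\Theta).\tag{7.6}$$

Let $u_1$, and $u_2$ if $g=1$, realize the minima $m_1,m_2$ of $L_0$. We transport these endomorphisms to each conjugate of $A$.

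### 7.2. Bounding $B$

**Case 1: $m_1\ge\mathcal L^{1/100}$.** By (7.6) and Proposition 6.1,
$$B\ll\mathcal L^{1/2}+h\mathcal L^\varepsilon\big(\rho+m_1^{-1/2}+\rho^{-1}m_2^{-1/3}\big).$$
To make the last term small we use a larger radius. The proof in §6 uses only that $\mathcal L^{-1/4}\le\rho\le1/4$, so Proposition 6.1 and (7.6) hold for every radius in this range. Take $\rho=\mathcal L^{-1/600}$ in this case. Since $m_2\ge m_1$, we get $B\ll\mathcal L^{1/300}+h\mathcal L^{\varepsilon-1/600}=o(h)$.

**Case 2: $m_1<\mathcal L^{1/100}$ and $m_2\ge\mathcal L^{1/10}$.** With $\rho=\mathcal L^{-1/4}$, the same estimates give
$$m_1\mathbb E\bar y\ll\mathcal L^{1/100}\big(\mathcal L^{1/4}+h\mathcal L^{\varepsilon-1/30}\big)=o(h).$$
We have $y_1\le\bar y$. If $(u_1,J)\ne0$, then $m_1|x'|\gg1$, so $y_2\ll m_1\bar y$.

Otherwise $e_2$ is an eigenvector of $u_1$, by (3.1). Then $m_1$ is an integer. The identity components $\mathcal E_\pm$ of $\ker(u_1\mp m_1)$ are elliptic curves, and $e_2$ lies in the homology of one of them. The isogeny $\mathcal E_+\times\mathcal E_-\to A$ has degree $O(m_1^4)$, so $h(\mathcal E_+)+h(\mathcal E_-)\le h+o(h)$. By (7.5) and (5.4),
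$$B\le\tfrac43\cdot\tfrac12\cdot12h+o(h)=(8+o(1))h.$$

If $A$ is simple, then $g=2$ and there are no elliptic curves in $A$. So Cases 1 and 2 give $B=o(h)$. The function $|\chi_{10}|(\det\operatorname{Im}Z)^5$ is bounded above, since $\chi_{10}$ is a cusp form. Thus (7.3), (7.4) and Theorem 5.1 give the asymptotic formula in Theorem A.

**Case 3: $m_2<\mathcal L^{1/10}$.** The elements $u_1,u_2$ generate a quaternion algebra $\mathbb B\subset\operatorname{End}^0(A)$. Conjugates with $\bar y\le Cm_2$ have $y_2\ll m_2^2=o(h)$.

Consider a conjugate with $\bar y>Cm_2$. The integers $(u_i,x)$ vanish, so $\mathbb B$ preserves $\mathbb Qe_1+\mathbb Qe_2$ by (3.1). Hence $\mathbb B\simeq M_2(\mathbb Q)$ is the full endomorphism algebra of this plane. Some $u_i$ moves the line $\mathbb Qe_2$, so $|e_1|\ll m_2|e_2|$. The matrices of $u_1,u_2$ in the basis $e_1,e_2$ therefore have integer entries $O(m_2^2)$.

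For each $i$, it follows that some integral combination $\beta$ of $1,u_1,u_2,u_1u_2$, with coefficients $O(m_2^C)$, maps the plane onto $\mathbb Qe_i$. Then $\mathcal E=\beta A$ is an elliptic curve with $e_i\in H_1(\mathcal E)$. Its norm endomorphism $N_{\mathcal E}$ is $\deg\mathcal E$ times the orthogonal projector, and is primitive [BL, §5.3]. So $\beta\beta^\dagger$ is a positive integer multiple of $N_{\mathcal E}$. Thus $\mathcal E$ belongs to the set
$$\mathcal S=\{\mathcal E\subset A:\ N_{\mathcal E}\in\mathbb B,\ \deg\mathcal E\le(2m_2)^C\},$$
whose definition is Galois equivariant. The curves attached to $e_1$ and $e_2$ are different, because $\langle e_1,e_2\rangle=0$.

For $\mathcal E\in\mathcal S$, one of the maps $(1,u_i):\mathcal E^2\to A$ is an isogeny, of degree $O(m_2^C)$. So $2h(\mathcal E)\le h+o(h)$. By (7.5) and (5.4),
$$B\le(8+o(1))\,h\sum_{\mathcal E\in\mathcal S}\frac1{\deg\mathcal E}+o(h).$$

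To $\mathcal E$ attach the point $(k,u)=(\deg\mathcal E,\ 2N_{\mathcal E}-\deg\mathcal E)$. It lies in the lattice $\mathbb Z\oplus(L\cap(\mathbb Qu_1+\mathbb Qu_2))$, which has covolume $\gg m_2$. Distinct curves give points on distinct rays of the circular cone $Q(u)=k^2$.

Three such points are linearly independent. If they have $k\le Y$ and their directions lie in an arc of length $\vartheta$, their determinant is $O(Y^3\vartheta^3)$. Hence $Y\vartheta\gg m_2^{1/3}$. So at most two curves have degree at most $cm_2^{1/3}$, and for larger $Y$ the number of degree at most $Y$ is $O(Ym_2^{-1/3})$. Therefore
$$\sum_{\mathcal E\in\mathcal S}\frac1{\deg\mathcal E}\le\frac12+\frac12+O\big(m_2^{-1/3}\log2m_2\big).$$

We conclude that $B\le9h$, and hence that (7.2) holds, unless $\mathbb B\simeq M_2(\mathbb Q)$ and $m_2$ is at most an absolute constant.

### 7.3. The remaining modular curves

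Pairs $(u_1,u_2)$ with a given positive definite Gram matrix form finitely many $\mathrm{Sp}_4(\mathbb Z)$-orbits. So each remaining $A$ is a fibre $A_w$ of one of finitely many, effectively determined, families of principally polarized abelian surfaces. Each family is defined over a modular curve $Y(n)$ with $n\ge3$, and is isogenous to the square of the universal elliptic curve.

Fix such a family. Since it contains $A$, its generic member is a Jacobian. It therefore comes from a non-isotrivial semistable family of genus two curves over $X(n)$. Let $b$ be the genus of $X(n)$. The Hodge bundle has degree twice that of the universal elliptic curve, namely $2b-2+\#\{\text{cusps}\}$.

Tan's strict Arakelov inequality [Ta, Theorem 2] says that in genus two this degree is less than $2b-2+s$, where $s$ is the number of singular fibres. So there is a singular fibre over some point $w_0\in Y(n)$. The surface $A_{w_0}$ is a polarized product.

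The divisor $w_0$ is ample on $X(n)$. By Weil's height machine and (5.4), $h_{w_0}(w)\gg h$. Decompose $h_{w_0}(w)$ into local heights.

* The point $w_0$ is a component of the pullback of the boundary divisor $\delta_1$. So the local height at $p$ is at most $\theta_p+c_p$, where the constants $c_p$ depend only on the family and almost all vanish.
* At an infinite place, suppose $w$ is at small distance $\delta$ from $w_0$. Transporting the involution $(1,-1)$ of $A_{w_0}$ gives $u\in L$ with $Q(u)=1$ and $|u^-|\ll\delta$. It is not in $V_0$, since $A$ is not a polarized product. So the local height is $O(\lambda_\infty)$.

This proves (7.2) in the last case and completes the proof of Theorem A. ∎
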